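# Finding a second Hamiltonian cycle in a graph with odd degrees is PPA-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph whose degrees are all odd cannot have exactly one Hamiltonian cycle. Papadimitriou showed in 1994 that the resulting search problem, SMITH, lies in PPA. We prove that it is PPA-complete, even if every vertex but one has degree 3, and even if every degree is 3 or 5. We also prove that computing the output of Thomason's lollipop algorithm is PSPACE-hard on cubic graphs.

## 1. Introduction

If all degrees of a graph are odd, every edge lies on an even number of Hamiltonian cycles. Smith proved this for cubic graphs [14], and Thomason proved it in general [12]. So the following problem always has a solution.

> **SMITH.** Given a simple graph with all degrees odd and a Hamiltonian cycle, find another Hamiltonian cycle.

Thomason's proof uses *rotations*. Given a Hamiltonian path v₁…vₙ and an edge vₙvⱼ off the path, a rotation adds that edge and deletes vⱼvⱼ₊₁. In a cubic graph, the *lollipop algorithm* deletes the edge vₙv₁ from the given cycle. It then rotates, never undoing its last step, until the path closes into a new cycle.

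**Previous results.** Papadimitriou [11] introduced the class PPA with SMITH as a leading example, and its completeness has remained open. I know of no earlier hardness result for any subclass of TFNP.

The known lower bounds concern only the running time of the lollipop algorithm. It is exponential by work of Krawczyk [9] and Cameron [5], and Briański and Szady [4] obtained Ω(1.18ⁿ). On the algorithmic side, cubic instances can be solved in time O(1.23103ⁿ) and linear space [6], and bipartite Pfaffian instances in polynomial time [3]. Eppstein [7, §4.1] records as open both PPA-completeness and the complexity of the function computed by the lollipop algorithm.

**New results.**

**Theorem 1.** SMITH is PPA-complete under polynomial-time many-one reductions. This holds under either of the following restrictions:

- (a) every vertex but one has degree 3;
- (b) every vertex has degree 3 or 5.

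**Theorem 2.** Computing the cycle output by the lollipop algorithm is PSPACE-hard on cubic graphs.

That cycle is computable in polynomial space, so Theorem 2 is tight. Some authors reserve the name SMITH for cubic graphs. I do not prove PPA-hardness for exactly cubic graphs.

**Method.** We adapt two ideas from the MIT Hardness Group's proof that Push-1 is PSPACE-complete [10].

1. A graph orientation problem with no agent can be viewed as a token moving through gadgets. Here a Hamiltonian path orients an auxiliary graph, and its free end is the token.
2. Gadgets may have broken states, provided that forced checking traversals exclude those states. This is called postselection.

In [10] the checks run once, at the end. We must control every Hamiltonian path, including those unreachable from the given one. So our checking traversals stay in place as parts of the path, and each is withdrawn only after the next is installed. A false check closes a cycle, which a path cannot contain.

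We also use Bennett's compute–uncompute method [2], the known device of storing a computation trace to make steps local (see, for example, [15]), and a counting argument like Thomassen's [13].

## 2. A reversible machine with checks

### 2.1 The source problem

In LEAF, a circuit describes a graph of maximum degree 2 on {0,1}ⁿ⁻¹ in which 0 is a leaf. We use two known facts.

- Finding another leaf is PPA-complete [1, 11].
- Finding the other end of the path that starts at 0 is PSPACE-hard [8, 11].

Give each vertex u two slots, (u,0) and (u,1). A vertex of degree 2 assigns its edges to its slots in order, and a leaf assigns its edge to slot 1. Let π exchange the two slots of each edge, exchange the two slots of each isolated vertex, and fix slot 0 of each leaf.

Then π is a polynomial-time involution of {0,1}ⁿ with π(0)=0. Its fixed points correspond to the leaves.

### 2.2 Rules

A *program* is an acyclic branching program with one source. Each inner node queries a Boolean variable. Each sink is labelled "stop" or "flip v" for some variable v. We require that **no directed path to a sink "flip v" queries v**.

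There are two special variables A and B, and three *colours* 1, 2, 3. In each assignment one colour is disabled and the other two are *enabled*. The disabled colour is

- 3 if (A,B)=(0,0);
- 1 if (A,B)=(1,0);
- 2 if B=1.

The following four flips are called *allowed*. In each, the colour is enabled both before and after the flip.

| Variable flipped | Colour | Condition |
|---|---|---|
| B | 1 | A=0 |
| B | 3 | A=1 |
| A | 2 | B=0 |
| A | 1 | B=1 |

The third colour is there to reach PPA rather than PPAD. With two colours, the parity of the Hamming weight would orient the paths constructed below.

**Lemma 1.** From π we can construct in polynomial time a set of *data variables*, including A and B, and coloured programs Q_r, called *rules*, with the following properties. Say that rule r *applies* to an assignment if Q_r ends in a flip.

1. The rules that apply to an assignment have distinct, enabled colours.
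2. Every flip of A or B made by a rule is allowed.
3. The assignments to which exactly one rule applies correspond bijectively to the fixed points of π. The bijection is computable in polynomial time in both directions.

*Proof.* Take two circuits of fan-in at most 2.

- F maps x to y=min(x,π(x)) and the bit θ=[x>π(x)]. Its outputs are distinct gates that feed no gate of F.
- F′ maps y to π(y), [y≤π(y)] and [y=π(y)].

The *cells* are the inputs x₁,…,xₙ and the gates of both circuits. Let K be the set of all cells and X the set of inputs. Let Y consist of the outputs of F and the gates of F′. Pad F′ so that |X|+|Y| is odd.

Each cell c has two variables c⁰ and c¹. The cell is *blank* if both are 0, and it *holds* γ if only c^γ is 1. For J⊆K, let V(J) be the set of assignments in which A=B=0, the cells outside J are blank, and the cells of J hold their values on some common input x.

**The chain.** Starting from X, add the gates one at a time in topological order, those of F first. Then delete the non-output gates of F in reverse order, and finally delete the inputs. This gives distinct sets X=J₀, J₁, …, J_T=Y, where T=2|K|−|X|−|Y| is odd. They have three properties.

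- Each J_t contains X or Y. So each element of V(J_t) determines x, because x=y if θ=0 and x=π(y) if θ=1.
- The cell in which J_{t−1} and J_t differ is a function of at most three cells of the smaller set.
- Membership in V(J_t) is a conjunction of polynomially many conditions, each on O(1) variables.

For the last property, first check A, B, and which cells are blank or hold a value. While the sets grow, check that each present gate is correct. While they shrink, check that F′ is correct, that y≤π(y), that θ=0 if y=π(y), that each present input agrees with (y,θ), and that each present non-output gate of F is correct.

For 1≤t≤T we create a rule, of colour 2 if t is odd and colour 1 otherwise. Let J be the smaller of J_{t−1} and J_t, and let c be the differing cell. The rule checks the conditions for V(J) that do not involve c. It computes the correct value γ of c, checks that c^{1−γ}=0, and flips c^γ. If any check fails, it stops. This rule applies exactly on V(J_{t−1})∪V(J_t).

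**The two turns.** Consider the two pairs

(c,W) = (xₙ, V(X)) and (c,W) = (θ, the part of V(Y) with y≠π(y)).

In both, W is closed under changing the value held by c. For each pair, create six rules, one for each step below. The words give the values of c⁰c¹AB, and the labels give the colours.

```
1000 —1— 0000 —2— 0010 —3— 0011 —1— 0001 —3— 0101 —1— 0100
```

Each rule checks the conditions for W on all other variables. It then checks the three displayed bits that its step leaves unchanged, and flips the fourth.

The five inner words give assignments outside every V(J_t), and the two turns share no assignment. Properties 1 and 2 can now be read off the display, using that the first and last chain rules have colour 2. Exactly one rule applies precisely on the elements of V(Y) with y=π(y). This gives property 3. ∎

### 2.3 Flags and control programs

Add a variable φ_r, a *flag*, for each rule r. The flag has the colour of its rule. A *state* σ assigns all data variables and flags. It is *legal* if r applies whenever φ_r is set. A *position* is a pair (σ,i) in which σ is legal and colour i is enabled.

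For each colour i, define a polynomial-size program P_i.

1. Query the flags whose colour is not i. If one is set, evaluate the rules of colour i in turn, without performing their flips. At the first rule r that applies, flip φ_r. If none applies, stop.
2. Otherwise query the flags of colour i. If none is set, flip x₁⁰. If only φ_r is set, run Q_r and return its result. If several are set, stop.

We use a separate copy of Q_r at each occurrence. Then no path to "flip v" queries v.

**Lemma 2.**

(a) The positions (σ,i) at which P_i stops correspond bijectively to the fixed points of π.

(b) Let σ be any state on which P_i flips v. Suppose that, for each set flag φ_r≠v, the computation of Q_r on σ either queries v or ends in a flip. Then none of these computations queries v, and σ is legal for both values of v. If v is A or B, the flip is allowed.

*Proof.* (a) On a legal state, step 2 never stops. So P_i stops exactly when a flag φ_r of another colour is set and no rule of colour i applies. Only two colours are enabled. Hence r is the only applicable rule, φ_r is the only set flag, and i is the other enabled colour. Conversely, each assignment with exactly one applicable rule gives such a position. Now apply Lemma 1.

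(b) If v is a flag, no rule queries it, and P_i has verified that its rule applies. Otherwise there are two cases. Either no flag is set and v=x₁⁰, or just one flag φ_r is set and Q_r flips v without querying it. The claims follow in both cases, using Lemma 1(2). ∎

## 3. Gadgets

### 3.1 Cables, sites and the token

We will build a graph G from three kinds of pieces.

- *Cables* are disjoint edges. Their vertices are called *ends*. No other edge joins two ends.
- *Posts* are vertices adjacent only to ends.
- Z is a 7-cycle with vertices 0,…,6. Each of these has one further neighbour, which is an end.

The *sites* are the posts, each of capacity 2, and Z, of capacity 6.

One end, s, is adjacent to no site. Every other end is either *fixed*, with one adjacent site, or *mobile*, with two. We write e: p→q for a mobile end with *home* site p and *away* site q. The mobile ends are thus the arcs of a digraph D on the sites.

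A *placement* attaches every end other than s to one adjacent site. In our construction, when all mobile ends are home, every site is at capacity except one post, the *root*, which holds three ends. So if there are N cables and P posts, then 2N−1=2P+7, that is, N=P+4.

A *configuration* is a Hamiltonian path from s whose last vertex is an end, called its *free end*. A *dead end* is a configuration whose free end is fixed.

**Lemma 3.** Every Hamiltonian path from s uses every cable, passes through every post, and passes through Z three times.

*Proof.* The path visits all N cables. Between consecutive visits it passes through a site. It can pass through Z at most three times, so there are at most P+3=N−1 passages. Equality must hold throughout. In particular each cable is visited once, so its edge is used. ∎

In a configuration, therefore, exactly one vertex j of Z has its outer edge unused. This forces the three passages through Z to join the pairs

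(j−1, j+1), (j+2, j+3), (j+4, j+5), taken modulo 7. (1)

Attaching the free end to an adjacent site p gives a placement in which p has one end too many and every other site is at capacity. We say that the *token* is at p, and that the placement *yields* the configuration.

**Rotation fact.** If the token is at a post p and the placement yields a configuration, then it yields exactly two, and they differ by a rotation.

Indeed, the placement consists of a path from s to p and a cycle through p. One of the two cycle edges at p must be deleted.

**Notation.** We write e–e′ for a cable and e·e′ for two ends joined through a site. A *strand* e⋯e′ is a path that starts with the cable of e and finishes with the cable of e′.

Each gadget has an *entry* site. A mobile end from outside whose away site is the entry is a *caller*, written z. An *exit* is a mobile end of the gadget whose away site lies outside it. *Terminals* are ends whose cables will be specified in Section 4. A *context* lists the strands formed by the whole rest of the graph.

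In the displays below, each row is a configuration in the stated context.

### 3.2 Switch

A switch has posts p (the entry), q and u. Its fixed ends are f at p, R at q, and L at u. Its mobile ends are α: p→q, β: q→u, and an exit b with home u. It has the cable f–b and terminals L, α, β, R.

In the context s⋯L, α⋯β, R⋯z, the token passes through as follows.

```
s⋯L·b–f·α⋯β·R⋯z
s⋯L·b–f·z⋯R·β⋯α
s⋯L·b–f·z⋯R·α⋯β
s⋯L·β⋯α·R⋯z·f–b
```

An untouched switch is in *state 0*: it links L to α and β to R. A traversed switch is in *state 1*: it links L to β and α to R, and its cable f–b extends the caller.

An *idle switch* is a switch with the additional cable α–β.

### 3.3 Reader

A reader has posts p (the entry), u₀ and u₁. For each c∈{0,1} it has

- a fixed terminal T_c at u_c;
- a cable a_c–b_c, where a_c has home p and the exit b_c has home u_c;
- a switch λ_c, called a *lock*, whose caller is a_{1−c} and whose exit y_c has away site u_c.

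Put d=1−c. In the context s⋯T_c, T_d⋯z, the token leaves by exit b_c. Here f is the end of λ_c with that name.

```
s⋯T_c·b_c–a_c·a_d–b_d·T_d⋯z
s⋯T_c·b_c–a_c·z⋯T_d·b_d–a_d
      (λ_c is traversed)
s⋯T_c·b_c–a_c·z⋯T_d·b_d–a_d·f–y_c
s⋯T_c·y_c–f·a_d–b_d·T_d⋯z·a_c–b_c
```

A reader links T₀ to T₁, whether it is untouched or traversed.

### 3.4 Toggle

A toggle stores one variable. It has posts p (the entry), u₀ and u₁. Its fixed ends are f at p, L at u₀, and M at u₁. Its mobile ends are a₀: p→u₀, a₁: u₁→p, and b with home u₀. Its cables are f–b and a₀–M, and its terminals are L and a₁.

The end b calls an acyclic network of gadgets, the *body*. The last exit y of the body has away site u₁. In the context s⋯L, a₁⋯z we have:

```
s⋯L·b–f·a₀–M·a₁⋯z        (value 0)
s⋯L·b–f·z⋯a₁·M–a₀
s⋯L·a₀–M·a₁⋯z·f–b
      (the body is traversed)
s⋯L·a₀–M·a₁⋯z·f⋯y
s⋯L·a₀–M·y⋯f·z⋯a₁
s⋯L·a₀–M·y⋯f·a₁⋯z        (value 1)
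```

The caller is free again at the end, while the body stays traversed.

### 3.5 Stop

A stop is a single post, its entry, with two fixed terminals.

### 3.6 Twisted switch

The twisted switch is used once. Start from a switch and replace its posts p and q by Z. Add two fixed terminals g and h. The neighbours of Z are:

| Vertex of Z | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| End | z | α | β | R | g | h | f |

Here z is the only caller, α is now fixed, and β: Z→u.

By (1), if z is not attached to Z, the joints are f·α, β·R and g·h. If β is not attached to Z, they are α·R, f·z and g·h. So states 0 and 1 have the same links as in an ordinary switch, and both join g to h.

We use two contexts:

- (N) s⋯g, h⋯L, α⋯β, R⋯z;
- (T) s⋯α, L⋯R, β⋯g, h⋯z.

In (N), rows 1, 3 and 4 of the switch display are configurations. In (T), the configurations are:

```
s⋯α·f–b·L⋯R·β⋯g·h⋯z
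s⋯α·R⋯L·b–f·z⋯h·g⋯β
s⋯α·R⋯L·β⋯g·h⋯z·f–b
```

In neither context does the placement with the token at Z yield a dead end. To see this, note that the outside strands pair the vertices of Z as 56, 12, 03 in (N), and as 36, 24, 05 in (T). Detaching the fixed end at vertex j always leaves a closed cycle:

| j | Pairs from (1) | Cycle in (N) through | Cycle in (T) through |
|---|---|---|---|
| 1 | 02, 34, 56 | 5, 6 | 0, 2, 4, 3, 6, 5 |
| 3 | 24, 56, 01 | 5, 6 | 2, 4 |
| 4 | 35, 60, 12 | 1, 2 | 3, 5, 0, 6 |
| 5 | 46, 01, 23 | 0, 1, 2, 3 | 4, 6, 3, 2 |
| 6 | 50, 12, 34 | 1, 2 | 5, 0 |

## 4. The graph G

### 4.1 Calls

First modify P₁. Redirect all arcs that enter "flip A" to one new query of B, which flips A if B=1 and stops otherwise. By Lemma 1(2), this does not change the function computed.

The *network* of a program has a reader for each query and a stop for each stop sink. Exit b_c of a reader calls the gadget of the node's c-successor.

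The root is the home of three mobile ends e₁, e₂, e₃. The end e_i calls the network of P_i. Each variable v has a toggle, and an arc of P_i into "flip v" calls that toggle.

The body of the toggle of v consists of the following, in order.

1. If v=φ_r, a copy of the network of Q_r. All its arcs into flip sinks lead on to item 2. This is the checking traversal.
2. A chain of switches called *sensors*, three for each reader of v anywhere in G.
3. If v=B, one more switch O. If v=A, the twisted switch I.

Wherever several exits would call the same gadget, merge them by a binary tree of idle switches. Then idle switches have two callers, and other gadgets have at most one.

Let ρ\* be the reader for the new query of B in P₁. Replace its cable a₁–b₁ by two cables, a₁–g and h–b₁. While I is in state 0 or 1, these behave as the original cable.

### 4.2 Blocks

We group the remaining terminals into *blocks*. Each toggle, stop and idle switch is a block, with its two terminals in the order listed above. There are three further types.

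**Orientation blocks.** For each reader, take one of its three sensors and add the cables α–T₀ and T₁–β. The block runs from the sensor's L to its R. If the sensor has state c, the block enters the reader at T_c.

**Lock blocks.** For each lock λ_c, take another sensor μ of the same reader. Write L, α, β, R for the terminals of λ_c, and use primes for those of μ. Put (γ,δ)=(α′,β′) if c=0, and (γ,δ)=(β′,α′) if c=1. Add the cables

α–L′, γ–β, R–δ.

The block runs from L to R′. Writing ~ for a link through a switch, the four cases are:

| State of λ_c | State of μ | Result |
|---|---|---|
| 0 | c | `L~α–L′~γ–β~R–δ~R′` |
| 1 | c | `L~β–γ~L′–α~R–δ~R′` |
| 0 | 1−c | `L~α–L′~δ–R~β–γ~R′` |
| 1 | 1−c | closed cycle `α~R–δ~L′–α` |

The first row also shows that, on a path from s through this block, λ_c has the switch context when μ has state c. Likewise μ has the switch context when λ_c has state 0.

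**The root block.** It begins at L_O and has the cables

α_O–L_I, R_O–R_I, β_O–e₂, α_I–e₃, β_I–e₁.

Suppose I has state A and O has state B. Then the block links L_O to e₃ if (A,B)=(0,0), to e₁ if (A,B)=(1,0), and to e₂ if B=1. In each case it links the other two ends e_j to each other.

Now let e_i leave the root. If i is enabled, the block becomes one strand from L_O to e_i. If i is disabled, it contains a closed cycle.

For the four allowed flips, the strands around the switch being changed are as follows.

| Flip | Strands |
|---|---|
| B, colour 1, A=0 | `α_O–L_I~α_I–e₃·e₂–β_O` and `R_O–R_I~β_I–e₁` |
| B, colour 3, A=1 | `α_O–L_I~β_I–e₁·e₂–β_O` and `R_O–R_I~α_I–e₃` |
| A, colour 2, B=0 | `L_O~α_O–L_I`, `α_I–e₃·e₁–β_I` and `R_I–R_O~β_O–e₂` |
| A, colour 1, B=1 | `L_O~β_O–e₂·e₃–α_I`, `L_I–α_O~R_O–R_I` and `β_I–e₁` |

Finally, connect s and all the blocks in series by cables. **The lock blocks come first and the root block comes last.** This completes G, a simple graph of polynomial size.

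## 5. The dead ends of G

### 5.1 Runs

The computation of a program on a state traces a directed path in D through the program's network.

Let σ be legal. Each variable v with σ_v=1 has a *loop* in D. It consists of the arcs a₀ and b of its toggle, the path through its body determined by σ, and the arc a₁. Let Π(σ) be the placement in which exactly the ends on these loops are away. Its token is at the root.

The *run* of a position (σ,i) is a sequence of placements that starts at Π(σ) and moves one end at a time. It first moves e_i away, and then the ends along the computation of P_i, in order.

- If P_i stops, the run finishes with the token at a stop.
- Suppose P_i flips v from 0 to 1, giving σ′. The run next moves the ends on the loop of v away, in order. It then moves the ends of the computation path home, in reverse order, and finishes at Π(σ′).
- If P_i flips v from 1 to 0, giving σ′, the run is the reverse of the run of (σ′,i).

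These definitions make sense by Lemma 2(b). The pair (σ′,i) is a position with the same computation path, and the loops of the other variables are unchanged.

**Lemma 4.** At every move of a run, leaving the moving end detached gives a configuration. The last placement of a stopping run yields exactly one dead end. No other placement on a run yields a dead end.

*Proof.* A traversed switch or reader takes one cable out of its block and appends it to its caller. So does a toggle whose body is being traversed. The cable taken by a lock ends up inside its reader. The other cables taken along a computation form one strand, the *trail* of that computation. The trail of a complete loop lies inside the block of its toggle.

Suppose the run flips v. No reader of v is touched during the run, by Lemma 2(b) and the convention on programs. So all locks of readers of v have state 0. For every variable w that is not flipped, the sensors have state σ_w, and only locks λ_c with c=σ_w are used. Thus no lock block is in its bad case.

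Consider a moment when the token is between two gadgets, counting locks as parts of their readers. Every block is then a single strand, including the root block, since i is enabled. So we have a Hamiltonian path consisting of s, the blocks in order, e_i, and the current trail.

It remains to check that each gadget is met in its required context.

- For toggles and idle switches this is immediate.
- A reader of w is entered at T_c with c=σ_w. Its lock λ_c lies in an earlier block, whose sensor has state c. So both have their contexts.
- A sensor of v has its context because its reader is untouched and that reader's locks have state 0.
- For O, use the first two rows of the root table.
- Suppose A is flipped by colour 2. Then B=0 and ρ\* is untouched, so the path crosses ρ\* from T₀ to T₁. It meets g and then h before the root block. The third row of the root table gives context (N).
- Suppose A is flipped by colour 1. Then the current trail contains a₁–g·h–b₁ from ρ\*. The fourth row gives context (T).

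The displays in Section 3 now prove the first claim.

At an intermediate placement with the token at a post, the two adjacent moves give two configurations with mobile free ends. By the rotation fact there are no others. Section 3.6 covers the token at Z. The root has no fixed end. At a stop, one configuration frees the caller, and the other frees a fixed end. ∎

### 5.2 There are no other dead ends

**Lemma 5.** Every dead end is yielded by the last placement of a stopping run. Hence the dead ends of G correspond bijectively to the fixed points of π, in polynomial time in both directions.

*Proof.* Take any dead end and attach its free end. The token is then at a site p other than the root. By the capacities, the ends that are away form a 0/1 flow of value one in D, from the root to p.

The root and the networks of the P_i form an acyclic part of D that no arc enters. Let D_w be the part formed by the toggle of w and its body. No arc leaves D_w. Every cycle in D_w uses a₀, which is the only arc leaving the toggle's entry.

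The flow therefore consists of one path from the root to p, starting with some e_i, and at most one cycle in each D_w. If the path enters D_v, call v *active*. At most one variable is active. If v is active, D_v can contain a cycle only when p is the entry of its toggle.

Define a state σ. For inactive w, put σ_w=1 exactly when D_w contains a cycle. For an active v, put σ_v=0.

**Step 1: completed queries are truthful.** Suppose the flow passes completely through a lock λ_c of a reader of an inactive variable w. That lock has state 1 and its sensor has state σ_w. If c≠σ_w, their block contains a closed cycle. A Hamiltonian path contains no cycle, so c=σ_w.

**Step 2: (σ,i) is a position, and the cycles are the correct loops.**

Suppose first that no variable is active. By Step 1, each cycle follows the computation determined by σ. The cycle of a flag φ_r gets through the network of Q_r, so r applies. Thus σ is legal. The root block contains no closed cycle, so i is enabled.

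Now suppose v is active. The path in P_i reaches "flip v", so it does not query v. By Step 1 it is the computation of P_i on σ. For each set flag φ_r≠v, the cycle follows the computation of Q_r on σ up to the first query of v, if there is one. That computation therefore queries v or ends in a flip.

Lemma 2(b) now applies. None of these computations queries v, and σ is legal for both values of v. The body of v does not query v either. So all cycles are the correct loops. If v is A or B, then i is enabled because the flip is allowed. Otherwise i is enabled by the root block, as before.

**Step 3: an unfinished query is also truthful.** We have shown that the path to p follows the run of (σ,i), with one possible exception. It might finish inside a lock λ_c of a reader ρ of an inactive variable w, where c≠σ_w.

Suppose it does. The orientation block of ρ enters ρ at T_{1−c} and leaves it at T_c. Every later block is a single strand, since the lock blocks all come earlier and i is enabled. So a strand leads from T_c through the later blocks and the current trail to the caller z of ρ. The piece z·a_c–b_c·T_c closes this strand into a cycle, a contradiction.

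The placement therefore lies on the run of (σ,i). By Lemma 4 it is the last placement of a stopping run. The position can be read off the placement, so Lemma 2(a) gives the bijection. ∎

## 6. Reducing the degrees to three

In G, the end s has degree 1, fixed ends have degree 2, and mobile ends and vertices of Z have degree 3. Every post has degree 3, except for the entries of idle switches and toggles, which can have degree 4.

A post of degree 4 has one fixed end f and three mobile ends z₀, z₁, z₂. Let z₀ be α for an idle switch, and the caller for a toggle. The description of flows in Lemma 5 used only the capacities. It shows:

(∗) In any placement with the token at such a post, z₀ is attached to that post.

Replace each such post by a *fork*, which consists of

- posts p₀, p₁, p₂, q, and a vertex m adjacent to p₀, p₁, p₂;
- a switch S with terminals L, α, β, R, whose exit y has away site p₂;
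- fixed ends F₁ at p₁, F₂ at p₂ and Q at q, and a mobile end t: p₀→q;
- cables t–L, α–F₁, β–F₂ and R–Q.

Join f to p₀, z₀ to q, z₁ to p₁, and z₂ to the entry of S. Call the resulting graph G′. All its vertices have degree 3, except s and the fixed ends.

Count m as a cable whose two ends coincide. Each replacement then adds six cables and a net six posts, so Lemma 3 holds for G′.

**Lemma 6.** Contracting the forks gives a bijection from the dead ends of G′ to those of G. Each rotation at a replaced post becomes a sequence of rotations in G′.

*Proof.* Let j∈{1,2} and k=3−j, and consider the context s⋯f, z₀⋯z_j. Start with S in state 0, t at home, m joining p₁ to p₂, and z₀ at q. If j=2, then S has the switch context, and we first traverse it. Put y₁=z₁ and y₂=y. Successive rotations give:

```
s⋯f·t⋯F_j·m·F_k⋯Q·z₀⋯y_j
s⋯f·t⋯F_j·y_j⋯z₀·Q⋯F_k·m
s⋯f·m·F_k⋯Q·z₀⋯y_j·F_j⋯t
s⋯f·m·F_k⋯Q·t⋯F_j·y_j⋯z₀
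```

By Lemma 5, f is never free in a configuration of G. Together with (∗) and the rotation fact, this shows that every rotation at the replaced post has one of these two contexts. That proves the second claim.

Now take a dead end of G′ and attach its free end. Within a fork, the changes from the starting arrangement form a flow on the tree

z₁→p₁→m, z₂→S→p₂→m, m→p₀→q→z₀.

So the arrangement is determined by which of the z_j are attached to the fork and by where the token is.

A fork without the token has exactly one z_j attached. The first and last rows show that it then links f to z_j by a path covering the whole fork. Hence dead ends with the token outside the forks correspond bijectively to the dead ends of G.

Suppose the token is in a fork. The free end cannot be f, since contraction would give a configuration of G with f free. So the path enters the fork, leaves it, and re-enters to finish there. Cutting the path before the re-entry and contracting gives a configuration of G.

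As above, the context must be s⋯f, z₀⋯z_j. The placement is then one of those in the displayed sequence or in the traversal of S. At each of them, neither of the two possible free ends is fixed. This is a contradiction. ∎

## 7. Proofs of the theorems

Membership of SMITH in PPA is due to Papadimitriou [11]. Let H₀ be the dead end of G′ that corresponds to the fixed point 0. By Lemmas 5 and 6, we can compute H₀ in polynomial time, and any other dead end gives a solution of the LEAF instance.

### Proof of Theorem 1(a)

Take two copies of G′ and a new vertex w adjacent to both copies of s. Add a hub adjacent to w, to both copies of s, and to all fixed ends. The hub has odd degree, and every other vertex has degree 3.

Deleting the hub from a Hamiltonian cycle leaves a Hamiltonian path of the remaining graph. In that graph, w and both copies of s are cut vertices. So the path consists of w and one Hamiltonian path from s in each copy, each finishing at a fixed end.

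The Hamiltonian cycles thus correspond bijectively to ordered pairs of dead ends. Give the cycle (H₀,H₀) as input. Every other Hamiltonian cycle contains a dead end different from H₀. ∎

### Proof of Theorem 1(b)

List the fixed ends of G′ as t₀,…,t_M, where t₀ is the free end of H₀. Add new posts p₀,…,p_M and new cables x_j–y_j for 1≤j≤M. Write x_{M+1}=s. Add the following edges:

- t_jp_j, for 0≤j≤M;
- from each of y_j and x_{j+1} to both p_{j−1} and p_j, for 1≤j≤M;
- x₁p₀ and x₁p_M.

All degrees are now 3 or 5, except that p₀ and p_M have degree 4.

Take a second copy of this graph, marked by primes. Replace p₀x₁ and p₀′x₁′ by p₀x₁′ and p₀′x₁. Add the edges p₀p₀′ and p_Mp_M′. Now every degree is 3 or 5.

The number of cables equals the number of posts plus three for each copy of Z. As in Lemma 3, every Hamiltonian cycle therefore visits each cable once, fills every site to capacity with ends, and uses no edge between two posts. So it uses both p₀x₁′ and p₀′x₁. It thus gives a Hamiltonian cycle through p₀x₁ in each copy.

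Consider one copy. The sites of G′ absorb all but two of the ends of G′. So exactly two cycle edges leave G′, one at s and one at some t_j. The cycle therefore restricts to a dead end of G′.

If this dead end is H₀, then p₀ is filled by t₀ and x₁. This forces y₁ and x₂ onto p₁, then y₂ and x₃ onto p₂, and so on. So H₀ has exactly one extension, namely

p₀ x₁ y₁ p₁ … x_M y_M p_M H₀ p₀.

Give as input the Hamiltonian cycle formed from this extension in both copies. Every other Hamiltonian cycle contains a dead end different from H₀. ∎

### Proof of Theorem 2

We make one change before building G. Replace the stop sinks of P₁, P₂ and P₃ by one shared program. It tests whether the state is the stopping state for the fixed point 0, and ends at one of two stop sinks accordingly. The control networks remain acyclic, so the proofs above are unaffected.

The free end of a dead end is the second terminal of its stop. Hence H₀ finishes at a vertex t₀, and all other dead ends finish at one other vertex t₁.

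Consider the graph whose nodes are the Hamiltonian paths from s in G′ and whose edges are rotations. It has maximum degree 2, and its leaves are the dead ends. We determine the other leaf in the component of H₀.

Let C(σ,i) be the configuration obtained from Π(σ) by detaching e_i. The configurations for the two enabled colours differ by a rotation at the root.

Consecutive configurations of a run are also connected by rotations in G′. At posts this follows from Lemmas 4 and 6. At Z, the rotations cannot terminate inside Z, whose vertices all have degree 3. They must free a different one of its seven neighbours, and Section 3.6 leaves only one possibility.

Start at the stopping position for 0. Alternately change to the other enabled colour and execute that colour's program. Both operations are reversible, so this walk reaches a different stopping position. Its dead end is connected to H₀ by rotations, and so it is the other leaf.

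Throughout the walk some flag is set, since a flag is flipped only while another is set. The data therefore change only by applications of rules. Chain rules preserve the encoded string x. The first turn flips its last bit, and the second replaces it by π(x). All these moves stay on the same path of the LEAF graph. So the final dead end encodes the other end of the path that starts at 0.

It remains to make the graph cubic. Add a vertex w adjacent to s, t₀ and t₁. If necessary, subdivide ws so that the number of vertices of degree 2 is even. There are at least six such vertices, and they induce a graph of maximum degree 2. By Dirac's theorem its complement is Hamiltonian, and so has a perfect matching. Add that matching. The result is a simple cubic graph.

Extend H₀ through w to a Hamiltonian cycle. Start the lollipop algorithm with first vertex w, deleting t₀w. Each step adds an edge at the last vertex of the current path. Until the next dead end, that vertex is never incident with a matching edge. The algorithm therefore follows the rotations in G′, reaches t₁, and closes the cycle through w.

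Its output reveals the other end of the path from 0 in the LEAF graph, which is PSPACE-hard to find. ∎
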